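\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{que}{Question}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\co}{\mathrm{co}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\Eq}{\mathrm{Eq}}
\newcommand{\Suc}{\mathrm{Suc}}
\newcommand{\Min}{\mathrm{Min}}
\newcommand{\Max}{\mathrm{Max}}
\newcommand{\Bit}{\mathrm{Bit}}
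\newcommand{\Lev}{\mathrm{Lev}}
\newcommand{\First}{\mathrm{First}}

\begin{document}

\title{On the real numbers that are codegree Tur\'an densities of linear hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the set of all codegree Tur\'an densities of hypergraphs. A number $\alpha\in[0,1)$ is the codegree Tur\'an density of a finite family of uniform hypergraphs if and only if it can be approximated from below to within $1/N$ in nondeterministic time polynomial in $N$. Every such number is the codegree Tur\'an density of a single linear $k$-graph, for all sufficiently large $k$. The necessity follows from a structure theorem: for all $k>\ell\ge1$ and every family of $k$-graphs, the $\ell$-degree Tur\'an density is attained to within $\varepsilon$ by hypergraphs generated by a finite automaton whose size is polynomial in $1/\varepsilon$, independently of the family. In particular, the codegree Tur\'an density of a finite family is computable in every uniformity. The proofs combine exchangeable arrays, Fagin's theorem and Ramsey-type arguments.
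\end{abstract}

\section{Introduction}

Let $k>\ell\ge1$. For a $k$-uniform hypergraph ($k$-graph) $H$, let $\delta_\ell(H)$ be the least number of edges containing an $\ell$-set of vertices. Given a nonempty family $\cF$ of $k$-graphs, each with an edge, let $\ex_\ell(n,\cF)$ be the maximum of $\delta_\ell(H)$ over the $\cF$-free $k$-graphs $H$ on $n$ vertices. The limit
\[
\pi_\ell(\cF)=\lim_{n\to\infty}\frac{\ex_\ell(n,\cF)}{\binom{n-\ell}{k-\ell}}
\]
exists \cite{LM,MZ} and is called the $\ell$-degree Tur\'an density. For $\ell=1$ it is the usual Tur\'an density. For $\ell=k-1$ it is the codegree Tur\'an density of Mubayi and Zhao \cite{MZ}, and we write $\delta_{\co}$ and $\pi_{\co}$. A hypergraph is linear if no two edges share two vertices.

Much of the work on $\pi_{\co}$ concerns the values that it can take. For $k\ge3$, infinite families give every number in $[0,1)$ \cite{GPRS2,LiLiu,LZ1}. Finite families give a countable set, which is dense \cite{MZ} and contains all rationals in $[0,1)$ \cite{GPRS1}. For single $k$-graphs, the numbers $1-1/r$, including $0$, are accumulation points \cite{LLSS,PS}. Xiao and Yang \cite{XY} recently showed that every real number field is generated by the codegree density of a single $k$-graph. The hypergraphs of density zero have also been characterized \cite{DLLWY,KPSS,LZ2,YFC}.

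Ding, Lamaison, Liu, Wang and Yang \cite{DLLWY} asked whether linear $3$-graphs can have arbitrarily small positive codegree density. Fang and Chen \cite{FC} proved that they can, and that the same holds in every uniformity $k\ge3$. These results lead to the following question.

\begin{que}\label{que}
Which real numbers are codegree Tur\'an densities of finite families, of single hypergraphs, and of single linear hypergraphs?
\end{que}

We show that, when all uniformities are allowed, the three sets coincide and have the following description.

\begin{defi}
A real number $\alpha$ is \emph{certifiable} if some nondeterministic Turing machine behaves as follows on each input $N\in\N$. Every branch halts in time polynomial in $N$ (not in $\log N$) and outputs a rational number at most $\alpha$, and some branch outputs a number at least $\alpha-1/N$.
\end{defi}

All real algebraic numbers are certifiable, and so are $1/e$, $1/\pi$ and $\ln2$. Our main result is the following.

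\begin{theo}\label{main}
For $\alpha\in[0,1)$, the following statements are equivalent.
\begin{itemize}
\item[(i)] $\alpha$ is certifiable.
\item[(ii)] For every sufficiently large $k$, there is a linear $k$-graph $F$ with $\pi_{\co}(F)=\alpha$.
\item[(iii)] $\alpha=\pi_\ell(\cF)$ for some $k>\ell\ge1$ and some finite family $\cF$ of $k$-graphs.
\end{itemize}
\end{theo}

Theorem \ref{main} answers Question \ref{que}. The least uniformity that we obtain in (ii) depends on $\alpha$, and we do not determine the set of densities in a fixed uniformity.

To prove that (iii) implies (i), one needs finite certificates for lower bounds. For $\ell=1$, blow-ups of finite hypergraphs provide them. For $\ell\ge2$ blow-ups are of no use, since two copies of a vertex lie in no common edge. We replace them by hypergraphs whose vertices are words and whose edges are recognized by a finite automaton (Definition \ref{auto}). Each automaton comes with a \emph{value}, which is a checkable lower bound for the normalized minimum $\ell$-degree of all the hypergraphs that it generates.

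\begin{theo}\label{approx}
For all $k>\ell\ge1$ there is a constant $c$ with the following property. For every family $\cF$ of $k$-graphs and every integer $N\ge2$, there is an $\cF$-free $(k,\ell)$-automaton of size at most $N^c$ and value at least $\pi_\ell(\cF)-1/N$.
\end{theo}

So, for given $k$, $\ell$ and $N$, one finite list of constructions solves every $\ell$-degree Tur\'an problem to within $1/N$.

\begin{cor}\label{cor}
(i) For all $k>\ell\ge1$ there is an algorithm which, given a finite family $\cF$ of $k$-graphs and $N\in\N$, computes $\pi_\ell(\cF)$ to within $1/N$.

(ii) No algorithm decides, given $k$ and a linear $k$-graph $F$, whether $\pi_{\co}(F)=1/2$.
\end{cor}

Theorem \ref{approx} is in the spirit of Lamaison's theorem that palettes determine the uniform Tur\'an density of $3$-graphs \cite{Lam}. Its proof studies a measurable hypergraph near its diagonals, as in the repair theorems of Austin and Tao \cite{AT} and Petrov \cite{Pet}. The additional difficulty here is to preserve the degree of every $\ell$-set. For the usual Tur\'an density of finite families, undecidability was proved by Li and Liu \cite{LiLiuT}. Our construction of $F$ borrows three ideas: averaging over circular intervals \cite{MZ}, using products to pass from a family to one hypergraph \cite{DLLWY,XY}, and sparsifying a blow-up at random \cite{NR}.

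\section{Preliminaries}

In this section we define automata and state the known results that we use. Fix $k>\ell\ge1$ and put $g=k-\ell$.

Given integers $M\ge k$ and $b\ge2$, let $V_t=[M]\times[b]^t$, ordered lexicographically. For $t\ge1$ we write $x\in V_t$ as $(\bar x,d)$, where $\bar x\in V_{t-1}$ is the \emph{parent} and $d$ is the \emph{digit} of $x$. For $S\subseteq V_t$, let $\bar S=\{y_1<\dots<y_j\}$ be the set of parents. The \emph{shape} of $S$ is
\[
\sh(S)=(B_1,\dots,B_j),\qquad B_i=\{d:(y_i,d)\in S\}.
\]
This shape has \emph{size} $|S|$ and \emph{length} $j$. A subset $X\subseteq S$ is \emph{separated} if no element of $X$ shares its parent with another element of $S$. The \emph{positions} of $X$ in $S$ form the image of $X$ under the increasing bijection $S\to[|S|]$.

\begin{defi}\label{auto}
A \emph{$(k,\ell)$-automaton} consists of $M$, $b$ and the following data:
\begin{itemize}
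\item a finite set of states $q$, each with an arity $|q|\in[k]$, and an initial state $q_0$ of arity $k$;
\item for each state $q$ and shape $\sigma$ of size $|q|$, a state $q\cdot\sigma$ whose arity is the length of $\sigma$;
\item a set of \emph{accepted} pairs $(q,S)$ with $S\subseteq V_0$ and $|S|=|q|$;
\item rationals $\varepsilon\ge0$ and $p(q,Y)\in[0,1]$, for all states $q$ and $g$-sets $Y\subseteq[|q|]$.
\end{itemize}
We require two conditions.
\begin{itemize}
\item[(P1)] Let $S\subseteq V_1$ have size $|q|$, and let $X\subseteq S$ be a separated $g$-set. Let $Y$ and $\bar Y$ be the positions of $X$ in $S$ and of $\bar X$ in $\bar S$. If $S'$ arises from $S$ by resampling the digits of $X$ independently and uniformly, then $\mathbb E\,p(q\cdot\sh(S'),\bar Y)\ge p(q,Y)$.
\item[(P2)] Let $U\subseteq V_0$ have size $|q|-g$, and let $I$ be the family of $g$-sets $X\subseteq V_0\setminus U$ with positions $Y$ in $U\cup X$. Then $(q,U\cup X)$ is accepted for at least $p(q,Y)|I|-\varepsilon\binom Mg$ sets $X\in I$.
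\end{itemize}
For $t\ge1$ and $S\subseteq V_t$, the pair $(q,S)$ is accepted if $(q\cdot\sh(S),\bar S)$ is. Let $H_t$ be the $k$-graph on $V_t$ whose edges are the $k$-sets $e$ with $(q_0,e)$ accepted. The automaton is \emph{$\cF$-free} if every $H_t$ is. Its \emph{value} is
\[
\min_Yp(q_0,Y)-2^k\varepsilon-k^2/M,
\]
and its \emph{size} is the number of bits needed to list all the data, with $M$ and $b$ in unary.
\end{defi}

A homomorphism $F\to H$ is a map of vertices that sends edges to edges. The next lemma is a standard form of supersaturation (see \cite{MZ}).

\begin{lem}\label{super}
Suppose that for every $\varepsilon>0$ and all large $n$, we have $F\to H$ for each $n$-vertex $k$-graph $H$ with $\delta_{\co}(H)\ge(\alpha+\varepsilon)n$. Then $\pi_{\co}(F)\le\alpha$.
\end{lem}
\begin{proof}
Fix a large $n_1$. By hypergeometric concentration, at least half of the $n_1$-subsets of a large such $H$ induce minimum codegree at least $(\alpha+\varepsilon/2)n_1$. So $H$ contains $\Omega(n^{n_1})$ copies of some $n_1$-vertex $G$ with $F\to G$. By Erd\H{o}s's theorem \cite{Er}, $H$ contains a blow-up of $G$ that contains $F$.
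\end{proof}

An \emph{array} is a family of random variables with values in a standard Borel space, indexed by the finite tuples $\bj=(j_1,\dots,j_n)$ of distinct positive integers. It is \emph{exchangeable} if its law is invariant under permutations of $\N$. A \emph{U-array} is a family $\theta=(\theta_K)$ of independent uniform variables in $[0,1]$, indexed by all finite sets $K\subseteq\N$. Put $\hat\theta_\bj=(\theta_{\{j_i:i\in I\}})_{I\subseteq[n]}$. For a Borel function $f$, let $f[\theta]$ be the array $(f(\hat\theta_\bj))_\bj$.

\begin{lem}[Aldous, Hoover and Kallenberg, {\cite[Theorems 7.22 and 7.28]{Kal}}]\label{AH}
Let $\theta,\theta'$ be independent U-arrays.

(i) Every exchangeable array has the law of $f[\theta]$ for some Borel function $f$.

(ii) If $f[\theta]$ and $f'[\theta]$ have the same law, then $f[\theta]=f'[\theta'']$ almost surely for some U-array of the form $\theta''_{\{j_1,\dots,j_n\}}=h(\hat\theta_\bj,\hat\theta'_\bj)$ with $h$ Borel.
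\end{lem}

It follows that representations can be \emph{extended}. If $(X,X')$ is exchangeable and $X$ has the law of $f[\theta]$, then $(X,X')$ has the law of $(f[\theta],f^*[\theta,\theta'])$ for some $f^*$. To see this, represent $(X,X')$ by (i) and apply (ii) to the first component.

\begin{lem}[Fagin, \cite{Fag}]\label{fagin}
For every isomorphism-closed class of finite relational structures in $\mathrm{NP}$, there is a first-order sentence, using additional relation symbols, such that a finite structure is in the class if and only if it can be expanded to a model of the sentence. The sentence can be computed from a machine for the class and its polynomial time bound.
\end{lem}

\section{Proof of Theorem \ref{approx}}

We first check that an automaton is a certificate for a lower bound.

\begin{lem}\label{sound}
The value of an $\cF$-free $(k,\ell)$-automaton is at most $\pi_\ell(\cF)$. If $\cF$ is finite and fixed, one can test in polynomial time whether given data form an $\cF$-free automaton.
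\end{lem}
\begin{proof}
For $U\subseteq V_t$ of size $|q|-g$, let $I_t(U,Y)$ consist of the $g$-sets $X\subseteq V_t$ that have positions $Y$ in $U\cup X$ and whose first coordinates differ from each other and from those of $U$. We claim that $(q,U\cup X)$ is accepted for at least
\[
p(q,Y)|I_t(U,Y)|-\varepsilon\binom Mgb^{tg}
\]
sets $X\in I_t(U,Y)$. For $t=0$ this is (P2). Let $t\ge1$ and $I_t(U,Y)\ne\emptyset$. Then there is a $\bar Y$ such that $I_t(U,Y)$ is obtained by adding arbitrary digits to the members of $I_{t-1}(\bar U,\bar Y)$, and $\sh(U\cup X)$ depends only on these digits. Apply the induction hypothesis for each choice of digits, sum, and use (P1). This proves the claim.

Taking $q=q_0$ and summing over $Y$ gives
\[
\delta_\ell(H_t)\ge b^{tg}\left(\min_Yp(q_0,Y)\binom{M-\ell}{g}-2^k\varepsilon\binom Mg\right),
\]
which is at least the value times $|V_t|^g/g!$. The first assertion follows.

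Conditions (P1) and (P2) can be checked directly. Fix $F\in\cF$ with $f$ vertices. A \emph{configuration} is an integer $f'\le f$ together with pairs $(q_e,S_e)$, $e\in E(F)$, where $S_e\subseteq[f']$ and $|S_e|=|q_e|$. It is initial if it is $(q_0,e)_{e\in E(F)}$ under a bijection $V(F)\to[f]$. It is final if some increasing map $[f']\to[M]$ makes all its pairs accepted. A move chooses a shape of size $f'$ and some length $f''$, thereby identifying $[f']$ with a subset of $[f'']\times[b]$, and replaces each pair by $(q_e\cdot\sh(S_e),\bar S_e)$. Some $H_t$ contains $F$ if and only if a final configuration can be reached from an initial one. There are polynomially many configurations and moves.
\end{proof}

Fix $\gamma\in[0,1]$. We work with \emph{labels}, which are names for independent uniform variables in $[0,1]$. An \emph{event} is an expression $E(\lambda_1,\dots,\lambda_d)$, where $E\subseteq[0,1]^d$ is Borel and the $\lambda_i$ are distinct labels. It is \emph{good} for a set $P$ of labels if its conditional probability, given the labels outside $P$, is almost surely at least $\gamma$.

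We use the following test for goodness. Let $Z$ be a $\{0,1\}$-valued exchangeable array, and let $P$ be a set of entries of a tuple $\bj$. Obtain $\bj^1,\bj^2,\dots$ from $\bj$ by replacing the entries in $P$ with new integers, all distinct. Consider the condition
\begin{equation}\label{lln}
\Pr\Big(\frac1u\sum_{i=1}^uZ_{\bj^i}<\gamma-\delta\Big)\le\frac1{u\delta^2}\qquad\text{for all }u\in\N,\ \delta>0.
\end{equation}
By Chebyshev's inequality, it holds if the $Z_{\bj^i}$ are conditionally independent with conditional means at least $\gamma$. It is preserved by limits in law. If $Z=f[\theta]$, then by the law of large numbers it implies that $\Pr(Z_\bj=1\mid\theta_K:K\cap P=\emptyset)\ge\gamma$ almost surely.

Fix Borel maps $\kappa_0,\kappa_1,\ldots:[0,1]\to[0,1]$ that are independent and uniform under Lebesgue measure. A \emph{substitution} turns a Borel set $E\subseteq[0,1]^d$ into $\{y\in[0,1]^{d'}:(u_1(y),\dots,u_d(y))\in E\}$, where each $u_i(y)$ has the form $y_j$ or $\kappa_n(y_j)$.

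Setting two labels of an event equal is meaningless, since the diagonal is a null set. The next lemma gives a way to identify labels at the cost of creating new ones.

\begin{lem}\label{merge}
Every Borel set $W\subseteq[0,1]^{d_0}$ belongs to a countable family $\cE$ of Borel sets, closed under substitutions, with the following property. Let $J$ be a finite set. To every event $A=E((j_1,s_1),\dots,(j_d,s_d))$ with $E\in\cE$ and labels in $J\times\N$, one can assign an event $A'$ whose labels are elements and subsets of $J$, so that the following hold.
\begin{itemize}
\item[(M1)] If the $j_i$ are distinct, then $A'=E(j_1,\dots,j_d)$. Otherwise, let $\bj$ list the distinct $j_i$ in order of first appearance. Then $A'=E'((j)_{j\in\bj},(K)_{K\subseteq\bj})$, where $E'\in\cE$ depends only on $E$, the $s_i$, and the pattern of equalities among the $j_i$.
\item[(M2)] If $A_1\cap\dots\cap A_u$ has probability zero, then so does $A_1'\cap\dots\cap A_u'$.
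\item[(M3)] Let $A$ be good for a set $P$ of its labels, and suppose that no label in $P$ shares its first coordinate with another label of $A$. Then $A'$ is good for the set consisting of the first coordinates of $P$ and all the sets $K$ containing one of them.
\end{itemize}
\end{lem}
\begin{proof}
We give one rule for $J=\N$. By (M1), it applies to any $J$ through any injection into $\N$. Take independent uniform variables $\zeta_j$ and $\omega_{j,s}$, and put
\[
\xi^n_{j,s}=2^{-n}\big(\lfloor2^n\zeta_j\rfloor+\omega_{j,s}\big).
\]
Each $\xi^n_{j,s}$ is uniform, and for fixed $n$ any finitely many of them have an absolutely continuous joint law. For a countable family $\cE$, let $X^n(\cE)$ be the array whose entry at $\bj$ records $(\zeta_j)_{j\in\bj}$ and the indicators
\[
Z^n_A=1_E(\xi^n_{j_1,s_1},\dots,\xi^n_{j_d,s_d})
\]
of all events $A$ with $E\in\cE$ whose list of distinct first coordinates is $\bj$. This array is exchangeable and lies in a compact metrizable space. Fix a nonprincipal ultrafilter on $\N$, and let $X(\cE)$, with components $\zeta_j$ and $Z_A$, be the limit in law along it. Enlarging $\cE$ does not change the joint law of the old components.

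Let $\eta$ be a U-array independent of $(\zeta_j)$. Define independent U-arrays $\theta^0,\theta^1,\dots$ by $\theta^i_K=\kappa_i(\eta_K)$, except that $\theta^0_{\{j\}}=\zeta_j$. Put $\cE_0=\emptyset$, so that $X(\cE_0)$ is represented by the variables $\theta^0_{\{j\}}$. Suppose that $X(\cE_i)$ has been represented in terms of $\theta^0,\dots,\theta^i$, which we may encode as one U-array. This writes each $Z_A$ as
\[
Z_A=1_{E'}\big((\zeta_j)_{j\in\bj},(\eta_K)_{K\subseteq\bj}\big),
\]
where $E'$ depends only on the data listed in (M1). Let $\cE_{i+1}$ be the closure under substitutions of $\cE_i$, $W$ and all these sets $E'$. By Lemma \ref{AH}, we can extend the representation to $X(\cE_{i+1})$ using $\theta^{i+1}$, without changing the sets $E'$ already chosen. Put $\cE=\bigcup_i\cE_i$, and let $A'$ be the event $Z_A=1$, with the labels $j$ and $K$ standing for $\zeta_j$ and $\eta_K$.

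If the $j_i$ are distinct, then $Z_A^n\to1_E(\zeta_{j_1},\dots,\zeta_{j_d})$ in probability by Lebesgue's density theorem. So we may take $A'=E(j_1,\dots,j_d)$ in this case, which proves (M1). In (M2), absolute continuity gives $\prod_iZ^n_{A_i}=0$ almost surely, and this passes to the limit. In (M3), the variables $\xi^n_\lambda$ with $\lambda\in P$ are independent of each other and of the remaining arguments of $Z_A^n$, whose law is absolutely continuous. So \eqref{lln} holds for every $n$ when the first coordinates of $P$ are replaced. Hence it holds in the limit, and (M3) follows.
\end{proof}

The idea now is to identify labels whenever vertices are replaced by their parents. We arrange this so that each event suffers only boundedly many identifications, which leaves only finitely many events.

\medskip
\noindent\textbf{Proof of Theorem \ref{approx}.}
Let $\gamma=\pi_\ell(\cF)$. Let $m$ be large in terms of $k$, and put $b=m^2$, $M=m^3$, $\varepsilon=1/m$ and $C=k^22^k$.

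\smallskip
\emph{Step 1: the initial event.}
Sample vertices $v_1,v_2,\dots$ independently and uniformly from an extremal $\cF$-free $k$-graph on $n$ vertices, and record which $k$-tuples form edges. Take a subsequential limit in law as $n\to\infty$, and apply Lemma \ref{AH}(i). We obtain a Borel set $W$, and for each ordered $k$-set $e$ an event $W((\theta_S)_{S\subseteq e})$. The events belonging to the edges of any copy of a member of $\cF$ have a null intersection. The degree condition gives \eqref{lln} in the limit. So for each $g$-set $X\subseteq e$, the event of $e$ is good for the labels $\theta_S$ with $S\cap X\ne\emptyset$.

\smallskip
\emph{Step 2: a hash function.}
A \emph{line} is a family of shapes $\sigma(d)$, $d\in[b]$, of size at most $k$, in which one set $B_i=\{d\}$ varies and the other sets are fixed. Two distinct lines are \emph{parallel} if they have the same length and the same $i$. Parallel lines share no shape. Choose a map $h$ from shapes of size at most $k$ to $\Z_m$ such that, for every $a\in\Z_m$, every line $\sigma$ and every line $\sigma'$ parallel to it,
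\begin{equation}\label{hash}
\Pr_d\big(h(\sigma(d))=a\big)\le\frac2m,\qquad
\Pr_d\big(h(\sigma(d))-h(\sigma'(d))=a\big)\le\frac2m.
\end{equation}
A random map works: there are $m^{O_k(1)}$ conditions, and each fails with probability at most $e^{-m/3}$ by Chernoff's bound.

\smallskip
\emph{Step 3: the transitions.}
Over $V_t$ we use \emph{settled} labels $(S,r,a)$ and \emph{pending} labels $(S,*)$. Here $S\subseteq V_t$, with $0\le|S|\le k$, is the \emph{support}, $r\in[k]$ is the \emph{rank}, and $a\in\Z_m$ is the \emph{colour}. All events below use sets from the family $\cE$ of Lemma \ref{merge}, and the supports in each event cover at most $k$ vertices.

Let $J$ be the set of settled labels over $V_{t-1}$. An injection from the labels in use into $J\times\N$ defines an operation on events, which we call a \emph{merge}. Rename the labels by the injection and apply Lemma \ref{merge}. Then replace each label $K\subseteq J$ by $\kappa_{n(K)}$ of the pending label $(S_K,*)$. Here $S_K$ is the union of the supports in $K$, and $n(K)$ is the index, in a fixed enumeration, of the image of $K$ under the increasing bijection $S_K\to[|S_K|]$. Labels are listed in order of first appearance. The map $K\mapsto(S_K,n(K))$ is injective, so the replacement preserves joint laws. Hence merges preserve null intersections.

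Let $\Phi$ be the following sequence of merges, applied to events with settled labels over $V_t$. The first is given by
\[
(S,r,a)\longmapsto\big((\bar S,r,a+h(\sh(S))),\ \#\sh(S)\big),
\]
where $\#$ enumerates the shapes. This is injective because $\bar S$ and $\sh(S)$ determine $S$. Then, for $r=k,k-1,\dots,1$ in turn, perform the \emph{rank $r$ merge}
\[
\lambda\longmapsto(\lambda,1)\quad(\lambda\text{ settled}),\qquad (S,*)\longmapsto((S,r,0),2).
\]

Say that an event is \emph{on $S$} if all its labels are settled, have support in $S$, and have rank at least $|S|$. We claim that $\Phi$ takes events on $S$ to events on $\bar S$. If $|\bar S|=|S|$, no labels of the event are identified. By (M1), $\Phi$ then only renames the supports and changes the colours. Suppose that $|\bar S|<|S|$. Before the merge of rank $|S|-1$, all settled labels of the event have rank at least $|S|$. That merge therefore identifies no labels, and by (M1) it leaves no pending label. The later merges do nothing, and all ranks are at least $|S|-1\ge|\bar S|$. This proves the claim.

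A state of arity $j$ will be an event on $[j]$, and $(q,S)$ will denote its image under the increasing bijection $[j]\to S$. Let $q_0=W(((S,k,0))_{S\subseteq[k]})$. By (M1) and the definition of $n(K)$, the formula
\[
\Phi(q,S)=(q\cdot\sh(S),\bar S)
\]
defines a state that depends only on $q$ and $\sh(S)$. We keep the states reachable from $q_0$.

Along any sequence of transitions the arity drops at most $k-1$ times. Each drop adds at most $k2^k$ labels, all of the form $(S,r,0)$, so every state has at most $C$ labels. Between two drops only the colours change, which gives at most $m^C$ possibilities. At a drop there are $m^{O_k(1)}$ choices for the shape. Hence there are $m^{O_k(1)}$ states.

\smallskip
\emph{Step 4: condition (P1).}
Call $q$ \emph{$Y$-good} if it is good for the labels whose supports meet $Y$. Put $\rho=2C^2/m$. Let
\[
p(q,Y)=\max\{0,\ \lfloor m\gamma\rfloor/m-\rho|q|\}
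\]
if $q$ is $Y$-good, and let $p(q,Y)=0$ otherwise.

Take $q,S,X,Y,\bar Y$ as in (P1), with $q$ being $Y$-good. If $|\bar S|=|S|$, the next state is always $\bar Y$-good, and (P1) holds. Suppose that $|\bar S|<|S|$. Call a label \emph{private} if its support meets $X$ or, after the first merge, $\bar X$. Since $X$ is separated, no merge identifies a private label with a non-private one. Also, $K$ contains a private label exactly when $(S_K,*)$ is private. So by (M3), a merge preserves goodness for the private labels unless it identifies two of them.

Two private labels can be identified by the first merge only if their supports $S_1,S_2$ satisfy $S_1\ne S_2$ and $\bar S_1=\bar S_2$. Then $S_1$ and $S_2$ contain a common $x\in X$, and their shapes run through parallel lines as the digit of $x$ varies. By \eqref{hash}, with probability at least $1-\rho$ the first merge identifies no two private labels and gives colour $0$ to none of them. In that case, the event has no private label $(S_1,r,0)$ when the rank $r$ merge begins, so the later merges identify no private labels either. The next state is then $\bar Y$-good and has smaller arity. This gives (P1).

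\smallskip
\emph{Step 5: acceptance.}
Sample all settled labels over $V_0$, and accept the pairs $(q,S)$ over $V_0$ whose events occur. For each copy of a member of $\cF$ in the complete $k$-graph on $V_t$, the events $(q_0,e)$ of its edges have a null intersection. So do their images under $\Phi^t$. There are countably many such copies, so the automaton is almost surely $\cF$-free.

For (P2), let $q$ be $Y$-good and condition on the labels supported in $U$. The expected number of accepted sets $X\in I$ is at least $\gamma|I|$. Group the other labels by the largest element of their support outside $U$. Changing one group changes the count by at most $\frac gM\binom Mg$. By the bounded differences inequality, this instance of (P2) fails with probability at most $\exp(-2\varepsilon^2M/g^2)=\exp(-2m/g^2)$. There are $m^{O_k(1)}$ instances, so all of them hold with positive probability.

We obtain an $\cF$-free automaton of size $m^{O_k(1)}$ and value at least $\gamma-O_k(1/m)$. Taking $m$ to be a large constant multiple of $N$ completes the proof.\hfill$\square$

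\section{Proof of the main theorem}

It remains to realize a certifiable number $\alpha\in(0,1)$. We build an infinite $k$-graph $T$ in which every codegree has measure at least $\alpha$. We then find a linear $k$-graph that has no homomorphism to $T$, but has one to every large $k$-graph of larger normalized codegree.

Choose an integer $s_0$ so large that $a_0=\lfloor s_0\alpha\rfloor$ satisfies
\begin{equation}\label{s0}
1\le a_0\le s_0-7,\qquad(a_0+2)^2\le a_0s_0.
\end{equation}
The number $\beta=s_0\alpha-a_0\in[0,1)$ is certifiable.

\begin{lem}\label{logic}
There are a finite relational signature $\Sigma$, containing binary symbols $\Eq,\Suc,Z$ and unary symbols $\Min,\Max$, and a quantifier-free $\Sigma$-formula $\psi$, with no equality sign and no variable repeated within an atom, such that the following holds. Call a $\Sigma$-structure on $\{0,\dots,N-1\}$ \emph{correct} if $\Eq,\Suc,\Min,\Max$ mean equality, successor, minimum and maximum, and $\psi$ holds for all values of its variables. Then for every $N\ge2$:
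\begin{itemize}
\item[(i)] in every correct structure, each $x$ satisfies $Z(t,x)$ for at most $\beta N$ values of $t$;
\item[(ii)] there is a correct structure $\mathfrak A_N$ in which $Z(t,x)$ means $(x-t)\bmod N<z$ for some integer $z\ge\beta N-2$, and in which each symbol other than the five named ones holds only on tuples of the form $(x_1,x_1,\dots,x_j,x_j)$.
\end{itemize}
\end{lem}
\begin{proof}
Consider the binary relations $Z$ on $N$-element sets for which the machine for $\beta$ has an output $y$ on input $N$ such that each $x$ satisfies $Z(t,x)$ for at most $\max\{0,y\}N$ values of $t$. This class is in NP, and its members satisfy (i). It contains the relation in (ii) with $z=\lfloor\max\{0,y\}N\rfloor$, where $y$ is the largest output.

Take the sentence given by Lemma \ref{fagin} and introduce a relation symbol for each subformula, with a dummy variable if needed. The definitions of these symbols are universal sentences, except for those of the form $R(\bx)\leftrightarrow\exists y\,R'(\bx,y)$. For these, add a symbol $R''(\bx,y)$ meaning that $R'(\bx,y')$ holds for some $y'\le y$. It is determined by a universal recursion using $\Min$ and $\Suc$, and $R$ is its value at the maximum. So a universal sentence suffices.

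Replace each auxiliary atom $R(x_1,\dots,x_j)$ by $R^\#(x_1,x_1,\dots,x_j,x_j)$, where $R^\#$ is a new symbol, and replace equality by $\Eq$. Finally, replace repeated occurrences of a variable $x$ in an atom by new variables $x'$, under the hypotheses $\Eq(x,x')$.
\end{proof}

\subsection{The hypergraph \texorpdfstring{$T$}{T}}

Let $\Gamma$ be the set of nonzero infinite binary sequences, with the coin-tossing measure. The \emph{level} of $x\in\Gamma$ is the position of its first $1$. Let $[x]_i$ be the integer whose binary expansion is given by the first $i$ digits of $x$. We identify truth values with $0$ and $1$, and define the following \emph{basic relations} on $\Gamma$.
\begin{itemize}
\item $\First(x)$ is the first digit of $x$, and $\Lev(p,p')$ says that $p$ and $p'$ have the same level.
\item Let $\bp=(p,p')$, where $p$ and $p'$ both have level $i$. Then $\Bit_\bp(x)$ is digit $i+1$ of $x$. For $R\in\Sigma$, $R_\bp(x_1,\dots,x_j)$ says that $R([x_1]_i,\dots,[x_j]_i)$ holds in $\mathfrak A_{2^i}$. These relations, which count $p$ and $p'$ among their arguments, are false when $\Lev(\bp)$ fails.
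\end{itemize}
The basic relations satisfy the following finitely many universal axioms. Each conclusion is regarded as a separate axiom.
\begin{itemize}
\item[(A1)] If both entries of $\bp$ satisfy $\First$, then $\Lev(\bp)$ holds, and $\Eq_\bp,\Suc_\bp,\Min_\bp,\Max_\bp$ are the usual relations on $\{0,1\}$ applied to the values of $\First$.
\item[(A2)] If $\Lev(\bp)$ holds and both entries of $\bq$ satisfy $\Min_\bp$ and $\Bit_\bp$, then $\Lev(\bq)$ holds and
\begin{align*}
\Eq_\bq(x,y)&\iff\Eq_\bp(x,y)\wedge\Bit_\bp(x)=\Bit_\bp(y),\\
\Min_\bq(x)&\iff\Min_\bp(x)\wedge\Bit_\bp(x)=0,\\
\Max_\bq(x)&\iff\Max_\bp(x)\wedge\Bit_\bp(x)=1,\\
\Suc_\bq(x,y)&\iff\big(\Eq_\bp(x,y)\wedge\Bit_\bp(x)<\Bit_\bp(y)\big)\\
&\qquad\quad\vee\big(\Suc_\bp(x,y)\wedge\Bit_\bp(x)>\Bit_\bp(y)\big).
\end{align*}
\item[(A3)] If $\Lev$ holds for every two of the four entries of $\bp$ and $\bq$, then $\Bit_\bp(x)=\Bit_\bq(x)$. If moreover $\Eq_\bp(x_i,y_i)$ holds for all $i$, then $R_\bp(\bx)=R_\bq(\mathbf y)$, for each $R\in\Sigma$.
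\item[(A4)] If $\Lev(\bp)$ holds, then $\psi$ holds with each $R$ replaced by $R_\bp$.
\end{itemize}
Let $r$ be three times the largest number of variables in an axiom, and set
\[
m=r+6,\qquad s=s_0m,\qquad a=a_0m,\qquad L=a+m+r.
\]
Then $\alpha s=a+\beta m$, and \eqref{s0} gives $L^2\le\alpha s^2$. For $i\in\Z_s$, let $A_i=\{i+1,\dots,i+L\}\subseteq\Z_s$.

The vertex set of $T$ is $\Z_s\times\Gamma$, with the product probability measure. The first coordinate $\chi(v)$ of a vertex $v$ is its \emph{class}, and basic relations refer to the second coordinate.

A \emph{query} has an ordered pair $(c_1,c_2)$ of distinct \emph{key} classes and \emph{prohibits} certain tuples $(w_1,\dots,w_j,v)$, where $j\le r$ depends on the query. For every key pair we take the following queries, one for each choice of the parameters.
\begin{itemize}
\item[(Q1)] For classes $c\ne c'$ and $i,i'\in\Z_s$: prohibit $(w,v)$ if $\chi(w)=c$ and $\chi(v)\notin A_i$, or if $\chi(w)=c'$ and $\chi(v)\notin A_{i'}$.
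\item[(Q2)] For a basic relation $R$ of arity $j$, distinct non-key classes $d_1,\dots,d_j$, and $i,i'\in\Z_s$: prohibit $(\bw,v)$ if $\bw$ has classes $d_1,\dots,d_j$, and either $R(\bw)$ holds and $\chi(v)\notin A_i$, or $R(\bw)$ fails and $\chi(v)\notin A_{i'}$.
\end{itemize}
The other two types have as parameters $\epsilon\in\{0,1\}$ and disjoint sets $A,D,B\subseteq\Z_s$ of sizes $a$, $m$, $4m$, where $D\cup B$ contains no key class.
\begin{itemize}
\item[(Q3)] Prohibit $(v)$ unless $\chi(v)\in A$, or $\chi(v)\in B$ and $\First(v)=\epsilon$.
\item[(Q4)] For distinct non-key classes $d_1,\dots,d_4\notin D\cup B$: prohibit $(p,p',t,u,v)$ if $p,p',t,u$ have classes $d_1,\dots,d_4$, the pair $\bp=(p,p')$ satisfies $\Lev$, and all three of the following fail:
\[
\chi(v)\in A;\qquad\chi(v)\in D\wedge Z_\bp(t,v);\qquad\chi(v)\in B\wedge\Eq_\bp(u,v)\wedge\Bit_\bp(v)=\epsilon.
\]
\end{itemize}
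Give the queries $\tau$ distinct positive multiples $n_\tau$ of $r+3$, and fix any $k>2\max_\tau n_\tau+2r+3$. A $k$-multiset of vertices is a non-edge of $T$ if it lies in one class, or if for some query $\tau$ it splits into a prohibited tuple $(w_1,\dots,w_j,v)$, $n_\tau$ vertices of class $c_1$, and $k-j-1-n_\tau$ vertices of class $c_2$. All other $k$-multisets are edges. Homomorphisms to $T$ need not be injective on edges.

\begin{lem}\label{lower}
If $F\not\to T$, then $\pi_{\co}(F)\ge\alpha$.
\end{lem}
\begin{proof}
It suffices to show that the neighbourhood of every $(k-1)$-multiset $U$ has measure at least $\alpha$. Indeed, $n$ independent random vertices of $T$ then span an $F$-free $k$-graph, and by Hoeffding's inequality its minimum codegree is at least $(\alpha-o(1))n$ with high probability.

Suppose that $\tau$ makes some $U\cup\{x\}$ a non-edge. Then the most frequent class in $U$ is $c_2$, and the second most frequent is $c_1$, with multiplicity between $n_\tau-1$ and $n_\tau+r+1$. So $U$ determines $\tau$, and $U$ does not lie in one class. If there is no such $\tau$, the non-neighbours of $U$ lie in at most one class, and we are done.

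The \emph{profile} of a multiset of vertices is its multiset of classes. In a splitting for $\tau$, the $k-1$ vertices other than $v$ have a prescribed \emph{base profile}. There are two base profiles for (Q1), and one for each other type. A base profile that differs from the profile of $U$ accounts for non-neighbours in at most one class. Since $(1-\alpha)s\ge6m$, we may assume that $U$ has a base profile. In a splitting of $U\cup\{x\}$ with that base profile, $\chi(v)=\chi(x)$.

For (Q1), it follows that at least $L-1$ classes consist of neighbours. For the other types, $U$ contains exactly one vertex in each class $d_h$. These vertices must form $\bw$ unless $\chi(x)$ is some $d_h$. If in addition $\chi(x)$ is not a key class, then $v=x$. So for (Q2), at least $L-r\ge\alpha s$ classes consist of neighbours. For (Q3), the neighbourhood has measure at least $(a+2m)/s$. For (Q4), if $\Lev(\bp)$ fails, then all but four classes consist of neighbours. If both entries of $\bp$ have level $i$ and $N=2^i$, the neighbourhood has measure at least
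\[
\frac1s\left(a+m\Big(\beta-\frac2N\Big)+\frac{4m}{2N}\right)=\alpha.\qedhere
\]
\end{proof}

The next lemma is a strong Erd\H{o}s--Hajnal property, like that of semi-algebraic relations \cite{APPRS}. It is the reason for naming levels by pairs and for doubling the variables in Lemma \ref{logic}.

\begin{lem}\label{EH}
For every $f$ there is $\delta>0$ with the following property. Given disjoint nonempty finite sets $X_1,\dots,X_f$ and a map from their union to $V(T)$, there are subsets $X_i'\subseteq X_i$ with $|X_i'|\ge\delta|X_i|$ such that, for any $k$ of these subsets, either all their transversals are mapped to edges or none is.
\end{lem}
\begin{proof}
Given real functions $u$ on $X$ and $u'$ on $X'$, we can keep at least a quarter of each set so that the sign of $u(x)-u'(x')$ is constant. Indeed, let the medians be $\mu\le\mu'$, say. Keep the points with $u\le\mu$ and those with $u'\ge\mu'$. Then on each side keep the larger of the two parts on which the function equals $\mu$ and differs from $\mu$. Note that if the resulting sign is zero, then both functions are constant.

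First make the class constant on each set. It now suffices to make each basic relation constant on each product of distinct sets, one at a time, keeping a fixed proportion at each step. This is clear for $\First$ and $\Lev$. For a relation with subscript $\bp$, compare the levels of the two entries of $\bp$. Either they always differ, so that the relation is false, or they equal a constant $i$.

In the second case, $\Bit_\bp$, $\Min_\bp$ and $\Max_\bp$ depend on one variable. Each of $\Eq_\bp$, $\Suc_\bp$ and $Z_\bp$ is determined by at most three comparisons between $[x]_i$ and $[y]_i$ plus a constant. For any other symbol, compare $[x_1]_i$ with $[x_2]_i$, then $[x_3]_i$ with $[x_4]_i$, and so on. If some pair always differs, the relation is false. Otherwise all these values are constant, and so is the relation.
\end{proof}

\subsection{Obstructions}

Call an $n$-vertex $k$-graph $H$ \emph{dense} if $\delta_{\co}(H)>\alpha n+2k$. We consider $k$-graphs with $2k$ distinct \emph{roots} $x_1,\dots,x_k,y_1,\dots,y_k$.

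\begin{lem}\label{obs}
There are rooted $k$-graphs $O_1,\dots,O_K$ with the following properties.
\begin{itemize}
\item[(O1)] No homomorphism $O_j\to T$ sends all the $x_i$ to one class and all the $y_i$ to another.
\item[(O2)] If $H$ is dense, every injective map of the roots into $H$ extends to a homomorphism $O_j\to H$ for some $j$.
\item[(O3)] If $H$ is dense and $z_1,\dots,z_k\in V(H)$ are distinct, the map $x_i,y_i\mapsto z_i$ extends to a homomorphism $O_j\to H$ for every $j$.
\end{itemize}
\end{lem}
\begin{proof}
Fix a key pair $(c_1,c_2)$ and consider only queries with this pair. Call a homomorphism to $T$ \emph{keyed} if it sends the $x_i$ to class $c_1$ and the $y_i$ to class $c_2$. For a query $\tau$ on tuples $(w_1,\dots,w_j,v)$, put
\[
C_\tau=\{x_1,\dots,x_{n_\tau},y_{n_\tau+1},\dots,y_{k-j-1}\}.
\]
If $C_\tau\cup\{\bw,v\}$ is an edge, then no keyed homomorphism sends $(\bw,v)$ to a tuple prohibited by $\tau$.

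Fix all parameters of a query of type (Q1) or (Q2) except $i$ and $i'$. A \emph{bundle} on $\bw$ consists of a new vertex $v$ and the edges $C_{\tau(i,i')}\cup\{\bw,v\}$ for more than $L^2$ pairs $(i,i')$. These pairs use more than $L$ values of $i$ or more than $L$ values of $i'$. But each class lies in only $L$ of the sets $A_i$. So the bundle rules out one of the two alternatives in the query, the same one for all keyed homomorphisms. For (Q1), it rules out $c$ or $c'$ as the class of $w$. For (Q2), it forces the value of $R(\bw)$, provided that $\bw$ has classes $d_1,\dots,d_j$.

A \emph{gadget} consists of the roots, at most $r$ \emph{data vertices}, at most one bundle for each tuple of data vertices and choice of parameters, and at most one \emph{test edge} $C_\tau\cup\{\bw,v\}$, where $\bw,v$ are data vertices and $\tau$ has type (Q3) or (Q4). A class is forced for a data vertex if the bundles rule out all other classes. The gadget is \emph{contradictory} if classes and truth values forced by its bundles violate one of (A1)--(A4), or make the tuple of its test edge prohibited. There are finitely many gadgets, and a contradictory gadget has no keyed homomorphism.

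\smallskip
\noindent\textbf{Claim.} \emph{If $H$ is dense, every injective map of the roots into $H$ extends to a homomorphism from some contradictory gadget.}
\smallskip

Suppose not, and identify the roots with their images. For any tuple $\bw$ of distinct non-roots and any choice of parameters, some vertex of $H$ lies in more than $\alpha s^2\ge L^2$ of the neighbourhoods of the sets $C_{\tau(i,i')}\cup\{\bw\}$. Fix one such bundle in every case.

For each non-root $w$, the bundles of type (Q1) rule out one class from each pair. So we can choose a class $\chi(w)$ such that all the others are ruled out. Let $V'$ be the set of non-roots whose class is not a key class. Call a tuple in $V'$ \emph{rainbow} if its classes are distinct. The bundles of type (Q2) give every basic relation a truth value on every rainbow tuple. By our assumption, with these classes and values,
\begin{itemize}
\item[(a)] the axioms hold whenever their variables form a rainbow tuple;
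\item[(b)] if $\tau$ has type (Q3) or (Q4) and prohibits a tuple $(\bw,v)$ of non-roots, then $C_\tau\cup\{\bw,v\}\notin E(H)$.
\end{itemize}

Order the classes by their sizes in $H$. Let $A$ consist of the $a$ smallest classes, and let $D$ consist of the next $m$ non-key classes. Then
\begin{equation}\label{mass}
|\chi^{-1}(A)|+\beta|\chi^{-1}(D)|\le\alpha n.
\end{equation}
To see this, let $e_1\le\dots\le e_s$ be the deviations of the class sizes from their mean, and put $h=a+m+2$. As $a+\beta m=\alpha s$, it suffices to show that $\sum_{i\le a}e_i+\beta me_h\le0$. This is clear if $e_h\le0$. Otherwise, since $a/h\ge1/3$ and $s-h\ge3m$,
\[
\sum_{i\le a}e_i\le\frac ah\sum_{i\le h}e_i\le-\frac ah(s-h)e_h\le-me_h.
\]

Call a subset of $V'$ \emph{wide} if it meets at least $m+r$ classes. Since $s-a\ge7m$, a set that is not wide misses at least $4m+4$ non-key classes outside $A\cup D$. We show by induction that for every $i\ge1$ there is a map $\nu:V'\to\{0,\dots,2^i-1\}$ with the following properties, where a \emph{marker} is a rainbow pair in $\nu^{-1}(1)$.
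\begin{itemize}
\item[(1)] All $2^i$ fibres of $\nu$ are wide.
\item[(2)] Every marker $\bp$ satisfies $\Lev$. On rainbow tuples that begin with $\bp$, the relations $\Eq_\bp$, $\Suc_\bp$, $\Min_\bp$, $\Max_\bp$ are the usual ones applied to the values of $\nu$.
\end{itemize}
Since $H$ is finite, this will prove the claim.

For $i=1$, take $\nu=\First$. Property (2) is (A1). If $\nu^{-1}(\epsilon)$ is not wide, choose $B$ among the classes that it misses, and let $\tau$ be the corresponding query of type (Q3). By (b) and \eqref{mass}, $C_\tau$ has at most $\alpha n+2k$ neighbours, a contradiction.

Now let $\nu$ be given for $i$, and put $N=2^i$. For $R\in\Sigma$, the value of $R_\bp(\bx)$, where $\bp$ is a marker and $(\bp,\bx)$ is rainbow, depends only on $\nu(\bx)$. For two choices that use disjoint sets of classes, this follows from (A3) and (2). Any two choices can be compared with a third on unused classes, by (1). These values therefore define a $\Sigma$-structure $\mathfrak B$ on $\{0,\dots,N-1\}$. Any assignment of values to the variables of $\psi$ has rainbow representatives, together with a marker. So $\mathfrak B$ is correct by (2) and (A4).

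In the same way, $\Bit_\bp(x)$ has the same value for all markers $\bp$ with $(\bp,x)$ rainbow. Put $\nu'(x)=2\nu(x)+\Bit_\bp(x)$. To obtain (2) for $\nu'$, add a marker for $\nu$ on two unused classes and apply (A2).

Suppose that the fibre of $\nu'$ at $2z+\epsilon$ is not wide, where $\epsilon\in\{0,1\}$. By Lemma \ref{logic}(i) and averaging, there is $t_0$ such that $Z(t_0,\nu(v))$ holds in $\mathfrak B$ for at most $\beta|\chi^{-1}(D)|$ vertices $v\in\chi^{-1}(D)$. By (1), there is a rainbow tuple $(p,p',t,u)$ with classes outside $D$ and $\nu$-values $(1,1,t_0,z)$. Choose a set $B$ of $4m$ non-key classes that are missed by the fibre, lie outside $A\cup D$, and differ from these four classes. Let $\tau$ be the corresponding query of type (Q4). By (b), every neighbour $v$ of $C_\tau\cup\{p,p',t,u\}$ is a root, or has class in $A$, or has class in $D$ and satisfies $Z(t_0,\nu(v))$. By \eqref{mass} there are at most $\alpha n+2k$ such vertices, a contradiction. So (1) holds for $\nu'$, and the claim is proved.

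\smallskip
Choose one contradictory gadget for each key pair, and glue these gadgets along their roots. Let $O_1,\dots,O_K$ be all the $k$-graphs obtained in this way. Then (O1) is immediate, and (O2) follows from the claim.

For (O3), note that $C_\tau$ is mapped to $\{z_1,\dots,z_{k-j-1}\}$. In each gadget, map the data vertices injectively outside $\{z_1,\dots,z_k\}$, choosing the last vertex of the test edge so that this edge is preserved. This is possible because $\delta_{\co}(H)>2k>k+r$. All edges of a bundle now have the same image apart from its new vertex, which we send to any neighbour of that image.
\end{proof}

\begin{lem}\label{single}
There is a $k$-graph $F_0$ such that $F_0\not\to T$, but $F_0\to H$ for every sufficiently large dense $H$.
\end{lem}
\begin{proof}
Take $n_0=k^2Ks^2$ disjoint edges $\{u_{i,1},\dots,u_{i,k}\}$, $i\in[n_0]$. For each $i$ and each $l\in[k-1]$, form a sequence
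\[
u_{i,l}=z_{i,l,0},\ z_{i,l,1},\ \dots,\ z_{i,l,K}=u_{i,l+1}
\]
whose inner vertices are new. For all $l\in[k-1]$, $j\in[K]$ and $i_1<\dots<i_k$, attach a copy of $O_j$ with roots $x_h=z_{i_h,l,j-1}$ and $y_h=z_{i_h,l,j}$, and with all other vertices new. This defines $F_0$.

Suppose that $F_0\to T$. No edge of $T$ lies in one class, so for each $i$ there are $l,j$ such that $z_{i,l,j-1}$ and $z_{i,l,j}$ receive different classes. For some $k$ values of $i$, the indices $l,j$ and the two classes are the same. This contradicts (O1).

A large dense $H$ contains a large matching. Order its edges, and order the vertices within each edge. Given $k$ of these edges and $l\in[k-1]$, apply (O2) with their $l$-th vertices as the $x_h$ and their $(l+1)$-th vertices as the $y_h$. This gives an index $j_l$. By Ramsey's theorem, there are $n_0$ edges on whose $k$-subsets $(j_1,\dots,j_{k-1})$ is constant. Map the $u_{i,l}$ to the vertices of these edges in order. Send $z_{i,l,j}$ to the image of $u_{i,l}$ if $j<j_l$, and to the image of $u_{i,l+1}$ otherwise. The map extends to the copies of $O_j$ attached for $(l,j)$ by (O2) when $j=j_l$, and by (O3) when $j\ne j_l$.
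\end{proof}

\subsection{Completing the proofs}

\noindent\textbf{Proof of Theorem \ref{main}.}
Clearly (ii) implies (iii). Assume (iii). On input $N\ge2$, guess data of size at most $N^c$ and test whether they form an $\cF$-free automaton. Output its value if they do, and output $0$ otherwise or if $N=1$. By Lemma \ref{sound} and Theorem \ref{approx}, this machine shows that $\alpha$ is certifiable.

Now assume (i). For $\alpha=0$, take a single edge. For $\alpha>0$, the construction above works for every sufficiently large $k$, and it remains to make $F_0$ linear. Let $\delta$ be given by Lemma \ref{EH} for $f=|V(F_0)|$. Replace each vertex $u$ of $F_0$ by a set $X_u$ of $n$ vertices, and keep each edge of this blow-up independently with probability $n^{4/3-k}$.

A \emph{box} is a choice of subsets of size at least $\delta n$ in the $k$ sets belonging to an edge of $F_0$. There are $2^{O(n)}$ boxes. By Chernoff's bound, with high probability each of them spans at least $\delta^kn^{4/3}/2$ edges. The expected number of pairs of edges with at least two common vertices is $O(n^{2k-2}n^{8/3-2k})=O(n^{2/3})$. For large $n$ we can therefore delete one edge from each such pair and obtain a linear $k$-graph $F$ in which every box still spans an edge.

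Since $F\to F_0$, Lemmas \ref{single} and \ref{super} give $\pi_{\co}(F)\le\alpha$. Suppose that $F\to T$, and take subsets $X_u'$ as in Lemma \ref{EH}. For each edge of $F_0$, these subsets form a box. It spans an edge of $F$, so all its transversals are mapped to edges of $T$. Choosing one vertex from each $X_u'$ gives $F_0\to T$, contrary to Lemma \ref{single}. Hence $F\not\to T$, and $\pi_{\co}(F)\ge\alpha$ by Lemma \ref{lower}.\hfill$\square$

\medskip
\noindent\textbf{Proof of Corollary \ref{cor}.}
For (i), we may assume that $N\ge2$. List all $\cF$-free automata of size at most $N^c$, using the test in Lemma \ref{sound}, and return the largest value.

For (ii), given a Turing machine, let $\alpha=\frac12+\frac1{15t}$ if it halts at step $t\ge1$, and let $\alpha=\frac12$ if it never halts. Simulating $N$ steps shows that $\alpha$ is certifiable, and \eqref{s0} holds with $s_0=14$ and $a_0=7$. From the machine we can compute $\psi$, the axioms, the queries, a suitable $k$, the contradictory gadgets, $F_0$ and $\delta$. We can then find a linear $F$ with an edge in every box by exhaustive search. It satisfies $\pi_{\co}(F)=1/2$ if and only if the machine never halts.\hfill$\square$

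\end{document}
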